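\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2.7cm]{geometry}

\title{The linear Hadwiger conjecture fails for correspondence coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corl}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\newtheorem*{theobis}{Theorem~\ref{theo:main}$'$}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\newcommand{\df}{\operatorname{def}}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}

\maketitle

\begin{abstract}
It was recently proved that graphs with no $K_t$ minor have list chromatic number $O(t)$~\cite{OAIlist}. The linear Hadwiger conjecture for correspondence coloring, studied by Dvo\v{r}\'{a}k and Yepremyan~\cite{DY}, predicts the same bound for the correspondence chromatic number $\chi_c$. We disprove this conjecture: for an absolute constant $c>0$ and every large $t$, we construct a graph $G$ with no $K_t$ minor and $\chi_c(G)\geq t(\ln t)^c$. Together with the Kostochka--Thomason bound, this shows that the largest correspondence chromatic number of a $K_t$-minor-free graph is $t(\ln t)^{\Theta(1)}$.
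\end{abstract}

\section{Introduction}

In list coloring, a color placed on a vertex rules out that same color at each of its neighbors. \emph{Correspondence coloring} (also called \emph{DP-coloring}), due to Dvo\v{r}\'{a}k and Postle~\cite{DP}, lets each edge decide separately which colors are in conflict.

\begin{defn}
A \emph{cover} $(L,H)$ of a graph\footnote{Graphs are finite and simple throughout. We write $[n]$ for $\{1,\ldots,n\}$.} $G$ consists of pairwise disjoint lists of colors $L(v)$, $v\in V(G)$, and a graph $H$ on their union whose edge set is made up of one matching between $L(u)$ and $L(v)$ for each $uv\in E(G)$. An \emph{$(L,H)$-coloring} is an independent set of $H$ with exactly one color from every list. The \emph{correspondence chromatic number} $\chi_c(G)$ is the smallest $k$ for which every cover of $G$ with lists of size $k$ has such a coloring.
\end{defn}

Matching equal colors along every edge recovers list coloring, so $\chi(G)\leq\chi_\ell(G)\leq\chi_c(G)$, where $\chi_\ell$ is the list chromatic number. Bernshteyn~\cite{Bernshteyn} showed that average degree $d$ forces $\chi_c(G)=\Omega(d/\ln d)$. Thus the greedy bound on $\chi_c$ is always correct up to a logarithmic factor, and the question is which assumptions on $G$ allow one to improve it. In several central cases the bounds known for list coloring have turned out to hold for correspondence coloring too. Planar graphs satisfy $\chi_c\leq 5$~\cite{DP}. Johansson's bound $O(\Delta/\ln\Delta)$ for triangle-free graphs of maximum degree $\Delta$ extends to $\chi_c$~\cite{Bernshteyn}, and it is now known to hold whenever a fixed clique is excluded~\cite{OAIclique}.

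Here we exclude a clique as a minor. Kostochka~\cite{Kostochka} and Thomason~\cite{Thomason} proved that $K_t$-minor-free graphs have average degree $O(t\sqrt{\ln t})$, so the greedy algorithm gives $\chi_c=O(t\sqrt{\ln t})$ for them. Hadwiger's conjecture~\cite{Hadwiger} that they are $(t-1)$-colorable was recently refuted~\cite{OAIcounter}, but its linear relaxation is true, even for lists:

\begin{theo}[OpenAI~\cite{OAIlist}]\label{theo:list}
There is a constant $C$ such that every $K_t$-minor-free graph $G$ satisfies $\chi_\ell(G)\leq Ct$.
\end{theo}

Other proofs were given by Gu and Xu~\cite{GX} and by Oum, Postle, and Wood~\cite{OPW}, and for ordinary coloring by Norin and Steiner~\cite{NS}.

The \emph{linear Hadwiger conjecture for correspondence coloring} is the assertion that Theorem~\ref{theo:list} holds with $\chi_c$ in place of $\chi_\ell$. Dvo\v{r}\'{a}k and Yepremyan~\cite{DY} verified it for dense random graphs. Chen, Liu, and Yan~\cite{CLY} sharpened their result and recorded the general problem as open. To our knowledge, the best lower bound so far was $(2-o(1))t$, which Steiner~\cite{Steiner} proved for list coloring. Our main result is that the conjecture is false, by a power of $\ln t$.

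\begin{theo}\label{theo:main}
There is a constant $c>0$ such that for every sufficiently large $t$, some $K_t$-minor-free graph $G$ satisfies
$$
\chi_c(G)\geq t(\ln t)^c.
$$
\end{theo}

In view of the Kostochka--Thomason bound, a power of $\ln t$ is the right kind of correction.

\begin{corl}
The maximum of $\chi_c(G)$ over all $K_t$-minor-free graphs $G$ is $t(\ln t)^{\Theta(1)}$.
\end{corl}

Our value of $c$ is very small, and we do not determine the best exponent.

The construction rests on a second result, concerning graphs with labeled edges. (We speak of labels so as to reserve the word ``color'' for covers.) A triangle is \emph{rainbow} if its edges carry three different labels. It turns out that rainbow triangles can be avoided altogether while every label class is pseudorandom in a strong sense.

\begin{theo}\label{theo:labels}
For every sufficiently large integer $\ell$, there is a graph $\Gamma$ on $n=2^{3\ell^{23}}$ vertices, with edges labeled by elements of $[2^\ell]$, that has the following properties.
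\begin{enumerate}
\item $\Gamma$ has no rainbow triangle.
\item Let $\lambda\in[2^\ell]$, and let each of $\mathcal A$ and $\mathcal A'$ be a family of at least $2^{-\ell}n$ pairwise disjoint nonempty subsets of $V(\Gamma)$ of size at most $\ell$. Then there are disjoint sets $A\in\mathcal A$ and $A'\in\mathcal A'$ such that every vertex of $A$ is joined to every vertex of $A'$ by an edge labeled $\lambda$.
\end{enumerate}
\end{theo}

The closest earlier work is the counterexample to Hadwiger's conjecture~\cite{OAIcounter}. There, large minors are excluded by showing that among many disjoint edges, some two are completely joined in the complement, which is an algebraically defined triangle-free graph. We exclude minors in the same way, for branch sets of unbounded size. Also as in~\cite{OAIcounter}, we study distributions on tuples with bounded marginal and joint densities, and our Lemma~\ref{lemma:cut} is a version for $\ell$-tuples of a cut lemma used there for pairs. Our graphs are defined without algebra, and no result of~\cite{OAIcounter} is needed.

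Section~\ref{sec:labels} contains the proof of Theorem~\ref{theo:labels}, whose main step is an entropy estimate. In Section~\ref{sec:main} we apply that theorem twice, at two different scales, to obtain Theorem~\ref{theo:main}. Besides basic properties of entropy, we only use the Chernoff Bound: a binomial variable $X$ with mean $\mu$ satisfies $\Pr(|X-\mu|\geq\delta\mu)\leq 2e^{-\delta^2\mu/3}$ for $0\leq\delta\leq1$.

\section{Proof of Theorem~\ref{theo:labels}}\label{sec:labels}

Asymptotic statements in this section refer to $\ell\to\infty$. Set
$$
q\coloneqq2^\ell,\quad R\coloneqq16\ell,\quad D\coloneqq\ell^{13},\quad y\coloneqq2^{\ell^{19}},\quad N\coloneqq y^3,\quad n\coloneqq N^{\ell^4}=2^{3\ell^{23}},\quad n'\coloneqq4^{-\ell}n.
$$

\subsection{The construction}

We start with a cover-free family in the sense of~\cite{EFF}, namely sets $J_1,\ldots,J_q\subseteq[R]$ such that
\begin{equation}\label{eq:coverfree}
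J_\lambda\not\subseteq J_\mu\cup J_\nu\quad\text{whenever }\lambda\notin\{\mu,\nu\}.
\end{equation}
Such sets exist, since independent uniformly random subsets of $[R]$ violate \eqref{eq:coverfree} with probability at most $q^3(7/8)^R<1$. By \eqref{eq:coverfree}, no union of two of these sets is all of $[R]$.

A \emph{point} is an element of $[R]\times[N]$. A \emph{table} is a function $\xi\colon[R]\times[D]\times[\ell]\to[N]$, and $\Xi$ is the set of all tables. For $\tau\in[R]$, a table $\xi$ determines the set of points
$$
P^\tau(\xi)\coloneqq\{(\tau,\xi(\tau,d,j))\,:\,d\in[D],\ j\in[\ell]\}.
$$

Give every vertex $v\in[n]$ a table $\xi_v$ and a function $f_v\colon[R]\times[N]\to[q]$, all chosen uniformly and independently. Distinct vertices $u$ and $v$ are joined in $\Gamma$ by an edge labeled $\lambda$ if
\begin{enumerate}
\item[(A)] for each $\tau\in J_\lambda$, the sets $P^\tau(\xi_u)$ and $P^\tau(\xi_v)$ intersect; and
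\item[(B)] for each $\tau\notin J_\lambda$, $f_u$ is identically $\lambda$ on $P^\tau(\xi_v)$ and $f_v$ is identically $\lambda$ on $P^\tau(\xi_u)$.
\end{enumerate}
A pair cannot qualify for two labels $\lambda\neq\mu$, as we see by applying (B) with some $\tau\notin J_\lambda\cup J_\mu$.

Property 1 holds for every outcome. Indeed, let $uv$, $uw$, $vw$ have labels $\lambda$, $\mu$, $\nu$ respectively, with $\lambda\notin\{\mu,\nu\}$, and take $\tau\in J_\lambda\setminus(J_\mu\cup J_\nu)$. By (A), some point lies in both $P^\tau(\xi_u)$ and $P^\tau(\xi_v)$. By (B), the value of $f_w$ at this point equals both $\mu$ and $\nu$. Hence $\mu=\nu$.

It remains to show that property 2 holds with high probability. The difficulty is that the families $\mathcal A$ and $\mathcal A'$ are chosen after the tables, so the tables within one of their members can be strongly correlated.

\subsection{The entropy estimate}

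Fix a label $\lambda$ and let $\Sigma\coloneqq[N]^{J_\lambda}$. All the notions introduced below depend on $\lambda$. The $d$-th \emph{row} of a table $\xi$ is the vector $\rho_d(\xi)\in\Sigma^\ell$ whose $j$-th entry is $(\xi(\tau,d,j))_{\tau\in J_\lambda}$. The entries of $\xi$ with $\tau\notin J_\lambda$ form its \emph{remainder}. The remainder determines the \emph{tail} of $\xi$, which is the nonempty set $\bigcup_{\tau\notin J_\lambda}P^\tau(\xi)$.

The tail of an $\ell$-tuple of tables is the union of their tails, so it has at most $RD\ell^2$ points. The tuple \emph{displays} a matrix $M\in\Sigma^{\ell\times\ell}$ if for every $i\in[\ell]$, the $i$-th row of $M$ is one of the $D$ rows of the $i$-th table.

\begin{defn}[Tests]
A \emph{test} consists of a set $W$ containing at least half of the matrices in $\Sigma^{\ell\times\ell}$ and, for each $M\in W$, a set $Z_M$ of at most $yRD\ell^2$ points. An $\ell$-tuple of tables \emph{passes} the test if its tail meets $Z_M$ for every $M\in W$ that it displays.
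\end{defn}

\begin{lemma}[Spread tuples fail]\label{lemma:entropy}
Let $X=(X_1,\ldots,X_\ell)$ be a random element of $\Xi^\ell$ such that
\begin{equation}\label{eq:caps}
\Pr(X_i=\xi)\leq\frac{8^\ell}{|\Xi|}\quad\text{and}\quad\Pr(X=\boldsymbol\xi)\leq\frac{n^\ell}{|\Xi|^\ell}\qquad\text{for all }i\in[\ell],\ \xi\in\Xi,\ \boldsymbol\xi\in\Xi^\ell.
\end{equation}
Then there is no test that $X$ passes with probability $1$.
\end{lemma}

\begin{proof}
If a random variable $Y$ takes values in a finite product set $\mathcal Y$, define its \emph{deficit} given $Z$ by $\df(Y\mid Z)\coloneqq\log_2|\mathcal Y|-\mathbf H(Y\mid Z)\geq0$, where $\mathbf H$ is the Shannon entropy in bits. Define $\df(Y)$ in the same way, without conditioning. We need three standard facts (see, e.g., \cite{CT}).
\begin{enumerate}
\item[(E1)] $\df(Y,Z)=\df(Z)+\df(Y\mid Z)$.
\item[(E2)] If $Z,Y_1,\ldots,Y_k$ are the restrictions of $Y$ to pairwise disjoint, possibly empty, sets of coordinates, then $\sum_j\df(Y_j\mid Z)\leq\df(Y)$.
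\item[(E3)] If $E\subseteq\mathcal Y$ has density $u>0$, then $\Pr(Y\in E)\geq u-\sqrt{\df(Y)}$ and $\Pr(Y\in E)\log_2(1/u)\leq\df(Y)+1$.
\end{enumerate}
Here (E1) is the chain rule and (E2) follows from it by subadditivity. The first bound in (E3) follows from Pinsker's inequality, and the second by conditioning on whether $Y\in E$.

By \eqref{eq:caps}, we have $\df(X_i)\leq3\ell$ and $\df(X)\leq\ell\log_2n=3\ell^{11}D$. For $\mathbf d=(d_1,\ldots,d_\ell)\in[D]^\ell$, let $M_{\mathbf d}$ be the random matrix whose $i$-th row is $\rho_{d_i}(X_i)$, and let $M_{\mathbf d}^{<i}$ consist of its first $i-1$ rows. We write $\avg$ for the average over all $\mathbf d$.

We first show that $M_{\mathbf d}$ is nearly uniform, by gaining a factor of $D$ twice. The $D$ shifts $\mathbf d+(j,\ldots,j)$, taken modulo $D$, select pairwise disjoint sets of coordinates of $X$. So (E1) and (E2) give
\begin{equation}\label{eq:first}
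\avg\df(X_i,M_{\mathbf d}^{<i})=\df(X_i)+\avg\df(M_{\mathbf d}^{<i}\mid X_i)\leq3\ell+\frac{\df(X)}{D}\leq4\ell^{11}.
\end{equation}
The variable $M_{\mathbf d}^{<i}$ does not depend on $d_i$. Applying (E2) to the pair $(X_i,M_{\mathbf d}^{<i})$ and the $D$ rows of $X_i$, we get
$$
\avg\df(\rho_{d_i}(X_i)\mid M_{\mathbf d}^{<i})\leq\frac{4\ell^{11}}{D}=\frac4{\ell^2}.
$$
Summing over $i$ yields $\avg\df(M_{\mathbf d})\leq4/\ell$. Now fix a test. By (E3) and concavity of the square root,
\begin{equation}\label{eq:half}
\avg\Pr(M_{\mathbf d}\in W)\geq\frac12-\frac2{\sqrt\ell}.
\end{equation}

Let $Y_i$ be the remainder of $X_i$. Its coordinates are disjoint from those of all the rows, so the argument for \eqref{eq:first} also shows that $\avg\df(Y_i,M_{\mathbf d})\leq4\ell^{11}$. A given point lies in the tail of a uniformly random table with probability at most $D\ell/N$. Therefore, among all pairs consisting of a remainder and a matrix $M$, those for which $M\in W$ and the tail meets $Z_M$ have density at most $yRD^2\ell^3/N\leq1/y$. By (E3) and a union bound over $i$,
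$$
\avg\Pr(M_{\mathbf d}\in W\text{ and the tail of $X$ meets }Z_{M_{\mathbf d}})\leq\ell\cdot\frac{4\ell^{11}+1}{\log_2y}=o(1).
$$
The tuple $X$ always displays $M_{\mathbf d}$. If it passed the test with probability $1$, the last estimate would contradict \eqref{eq:half}.
\end{proof}

\begin{lemma}[Covering the passing tuples]\label{lemma:cut}
For each test, there are a set $\Xi_0\subseteq\Xi$ of density at most $\ell8^{-\ell}$ and a set $\mathcal E\subseteq\Xi^\ell$ of density at most $n^{-\ell}$ such that every tuple passing the test either has an entry in $\Xi_0$ or belongs to $\mathcal E$.
\end{lemma}

\begin{proof}
Among the nonnegative measures on the passing tuples that obey the two bounds in \eqref{eq:caps}, take one of maximum total mass. This mass is less than $1$, or else we could scale the measure down to a probability distribution and contradict Lemma~\ref{lemma:entropy}. Let $\Xi_0$ be the set of tables at which one of the $\ell$ marginals attains its bound. Each marginal attains its bound at fewer than $8^{-\ell}|\Xi|$ tables. Let $\mathcal E$ be the set of passing tuples with no entry in $\Xi_0$. By maximality, each of them has mass exactly $n^\ell/|\Xi|^\ell$, so $|\mathcal E|<n^{-\ell}|\Xi|^\ell$.
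\end{proof}

\subsection{Completing the proof of Theorem~\ref{theo:labels}}

By a \emph{vertex tuple} we mean an $\ell$-tuple of distinct vertices of $\Gamma$, and we apply the above terminology to it through its tables. A matrix is \emph{rich} for a family of vertex tuples if it is displayed by $y$ members of the family whose tails are pairwise disjoint.

\begin{lemma}\label{lemma:rich}
With high probability, for every label $\lambda$ and every family of $n'$ pairwise disjoint vertex tuples, more than half of the matrices are rich.
\end{lemma}

\begin{proof}
Suppose that a family violates this, and let $W$ be the set of matrices that are not rich for it. For $M\in W$, take a maximal collection of members that display $M$ and have pairwise disjoint tails, and let $Z_M$ be the union of these tails. This defines a test that all $n'$ members pass.

Now fix $\lambda$ and a test, and take $\Xi_0$ and $\mathcal E$ from Lemma~\ref{lemma:cut}. If $n'$ disjoint vertex tuples pass the test, then either $n'/2$ vertices have tables in $\Xi_0$, or $n'/2$ disjoint vertex tuples have their tuples of tables in $\mathcal E$. The probability of this is at most
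$$
\binom n{n'/2}(\ell8^{-\ell})^{n'/2}+\frac{(n^\ell\cdot n^{-\ell})^{n'/2}}{(n'/2)!}\leq(2e\ell2^{-\ell})^{n'/2}+\frac1{(n'/2)!}\leq2^{-n'}.
$$
There are at most $N^{R\ell^2}$ matrices, so the number of choices for $\lambda$ and the test is at most $q(2^{RN}+1)^{N^{R\ell^2}}\leq2^{N^{17\ell^3}}$. Since $N^{17\ell^3}=o(n')$, the union bound finishes the proof.
\end{proof}

\begin{lemma}\label{lemma:accept}
With high probability, the following holds for every label $\lambda$. Let $A_1,\ldots,A_y,A'_1,\ldots,A'_y$ be pairwise disjoint vertex tuples such that the tails of the $A_i$ are pairwise disjoint, and so are the tails of the $A'_j$. Then for some $i$ and $j$, condition \textup{(B)} holds for all $u\in A_i$ and $v\in A'_j$.
\end{lemma}

\begin{proof}
Condition on the tables, and fix $\lambda$ and the tuples. The required event for $(i,j)$ prescribes $f_u$ on the tail of $A'_j$ for all $u\in A_i$, and $f_v$ on the tail of $A_i$ for all $v\in A'_j$. These are at most $2RD\ell^3=32\ell^{17}$ values, so the event has probability at least $2^{-32\ell^{18}}\geq y^{-1/2}$. By the disjointness assumptions, different pairs $(i,j)$ involve disjoint sets of values. Hence all $y^2$ events fail with probability at most $\exp(-y^{3/2})$. The number of choices for $\lambda$ and the tuples is at most $qn^{2\ell y}=\exp(o(y^{3/2}))$.
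\end{proof}

Fix an outcome satisfying both lemmas, and let $\lambda$, $\mathcal A$, $\mathcal A'$ be as in property 2. Each family has at least $2^\ell n'$ members. Keep $n'$ members of $\mathcal A$. They meet at most $\ell n'$ members of $\mathcal A'$, so we can keep $n'$ members of $\mathcal A'$ that avoid all of them. As $2\ell n'\leq n$, we may enlarge and order the kept sets so that they become pairwise disjoint vertex tuples. It is enough to prove property 2 for these two new families.

By Lemma~\ref{lemma:rich}, there is a matrix $M$ that is rich for the first family and whose transpose is rich for the second. Applying Lemma~\ref{lemma:accept} to the tuples that witness this, we find $A$ displaying $M$ and $A'$ displaying the transpose of $M$ such that (B) holds for all pairs between them. Let $u$ be the $i$-th vertex of $A$ and $v$ the $j$-th vertex of $A'$. The entry $M_{ij}\in[N]^{J_\lambda}$ occurs in a row of $\xi_u$ and in a row of $\xi_v$. So for each $\tau\in J_\lambda$, the point $(\tau,M_{ij}(\tau))$ lies in both $P^\tau(\xi_u)$ and $P^\tau(\xi_v)$. This is (A), and Theorem~\ref{theo:labels} follows.

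\section{Proof of Theorem~\ref{theo:main}}\label{sec:main}

Two disjoint sets of vertices \emph{touch} if there is an edge between them. The branch sets of a $K_t$ minor are disjoint and touch pairwise, so Theorem~\ref{theo:main} is a consequence of the following stronger statement, in which the sets need not be connected.

\begin{theobis}
For every sufficiently large $t$, there is a graph $G$ with at most $t(\ln t)^{1/500}$ vertices that does not contain $t$ disjoint, pairwise touching sets of vertices and satisfies
$$
\chi_c(G)\geq t(\ln t)^{1/20000}.
$$
\end{theobis}

\subsection{Outline of the proof}

Let $a$ be a large even integer. Asymptotic statements now refer to $a\to\infty$. Set
$$
m\coloneqq a^7,\qquad b\coloneqq m^5,\qquad g\coloneqq b^3,\qquad r\coloneqq\frac{bm}{8a},\qquad\beta\coloneqq a^{-3}.
$$
The elements of $[g]$ are called \emph{types}, and a \emph{typed graph} is a graph in which every vertex has been assigned a type. Our graph $G$ will be typed, and the vertices of each type will form a clique of some size $s$. We will show that $\chi_c(G)>ab^2s$, while $G$ does not contain $4b^2s$ disjoint, pairwise touching sets. Since $|V(G)|=b^3s$, most sets in such a family would have at most $b$ vertices.

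The cover of $G$ will be described by the following data.

\begin{defn}[Patterns; section graphs]
A \emph{pattern} assigns to every two distinct types $i$, $j$ a number $\gamma_{ij}=\gamma_{ji}\in\{1,2\}$ and a permutation $\pi_{ij}=\pi_{ji}^{-1}$ of $[m]$. In a \emph{random pattern}, all $\gamma_{ij}$ and $\pi_{ij}$ with $i<j$ are uniform and independent. Given a pattern, a number $\gamma\in\{1,2\}$, a set $U\subseteq[g]$, and a map $\sigma\colon U\to[m]$, the \emph{section graph} $Q(\gamma,\sigma)$ is the graph on $U$ in which $ij$ is an edge if and only if
$$
\gamma_{ij}=\gamma\quad\text{and}\quad\pi_{ij}(\sigma(i))=\sigma(j).
$$
\end{defn}

The first lemma turns a coloring of $G$ into a copy of a section graph in the complement of $G$.

\begin{lemma}[From colorings to section graphs]\label{lemma:reduction}
Fix a pattern. Let $G$ be a typed graph in which the vertices of each type form a clique of size $s$, where $s$ is a positive multiple of $4$. If $\chi_c(G)\leq ab^2s$, then there are a section graph $Q$ with $r$ vertices and, for each $i\in V(Q)$, a vertex $v_i\in V(G)$ of type $i$, such that $v_iv_j\notin E(G)$ whenever $ij\in E(Q)$.
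\end{lemma}

The proof is in Subsection~\ref{subsec:reduction}.

So the complement of $G$ must avoid all section graphs on $r$ types, and yet completely join many pairs of $b$-element sets. These demands are in tension. For a random pattern, a typical vertex of a section graph on $r$ types has degree of order $r/m=b/(8a)$, far below $b$, so one would expect to be able to embed the graph one vertex at a time. To prevent this, we forbid each $b$-element set to be joined to a few exceptional types.

\begin{defn}[Gaps; blocked types]
Fix a pattern and let $F$ be a typed graph. A \emph{$\gamma$-gap} is a pair of nonadjacent vertices of $F$ whose types $j$, $j'$ are distinct and satisfy $\gamma_{jj'}=\gamma$. We say that $F$ \emph{blocks} a type $i$ if there are $\gamma\in\{1,2\}$, $\alpha\in[m]$, and $S\subseteq V(F)$ such that
\begin{enumerate}
\item the vertices of $S$ have distinct types, all different from $i$;
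\item $S$ contains at least $\beta b^2$ $\gamma$-gaps; and
\item the types $j$, $j'$ of every $\gamma$-gap in $S$ satisfy $\pi_{jj'}(\pi_{ij}(\alpha))\neq\pi_{ij'}(\alpha)$.
\end{enumerate}
\end{defn}

A type blocked by an induced subgraph of $F$ is also blocked by $F$. The next two lemmas say that blocking is rare, but that it cannot be avoided inside a section graph.

\begin{lemma}[Few types are blocked]\label{lemma:few}
For a random pattern, with high probability, every typed graph with at most $b$ vertices blocks at most $2b$ types.
\end{lemma}

\begin{lemma}[Blocking stars]\label{lemma:stars}
For a random pattern, the following holds with high probability. Let $Q$ be a section graph with $r$ vertices whose edges are labeled with no rainbow triangle. Let $F\supseteq Q$ be a graph on the same vertex set with at most $br^2$ triangles, in which each vertex is its own type. Then there are $i\in V(Q)$ and $S\subseteq N_Q(i)$ such that all edges from $i$ to $S$ have the same label and $F[S]$ blocks $i$.
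\end{lemma}

These lemmas are proved in Subsections~\ref{subsec:few} and~\ref{subsec:stars}. In Subsection~\ref{subsec:last} we build $G$ from two graphs given by Theorem~\ref{theo:labels}. The first one supplies the bound on triangles required in Lemma~\ref{lemma:stars}. The second, much larger, has labels that record entire sets of vertices from the first level, and this lets us rule out the star produced by that lemma.

\subsection{Proof of Lemma~\ref{lemma:reduction}}\label{subsec:reduction}

Let $k\coloneqq ab^2s$. Then $m$ divides $k$ and $k\geq m^3s$.

\begin{claim}\label{claim:partitions}
There are partitions $\mathcal P_1$ and $\mathcal P_2$ of $[k]$ into parts of size $m$ such that every $s$-element subset of $[k]$ meets more than $s/4$ parts of at least one of them.
\end{claim}

\begin{proof}
Fix $\mathcal P_1$ and let $\mathcal P_2$ be its image under a uniformly random permutation of $[k]$. If the conclusion fails, then some union of $s/4$ parts of $\mathcal P_1$ and some union of $s/4$ parts of $\mathcal P_2$ have $s$ elements in common. This has probability at most
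$$
\binom{k/m}{s/4}^2\binom{sm/4}{s}\left(\frac{sm}{4k}\right)^s\leq\left(\frac{4ek}{sm}\right)^{s/2}\left(\frac{esm^2}{16k}\right)^s=\left(\frac{e^{3/2}}8\sqrt{\frac{m^3s}k}\right)^s<1.\qedhere
$$
\end{proof}

Enumerate the elements of each part $P$ of either partition as $P(1),\ldots,P(m)$. Let $L(v)\coloneqq\{v\}\times[k]$. For an edge $uv$ of $G$ whose ends have the same type, match $(u,z)$ to $(v,z)$ for every $z\in[k]$. If $u$ and $v$ have types $i\neq j$, match
$$
(u,P(\alpha))\quad\text{to}\quad(v,P(\pi_{ij}(\alpha)))\qquad\text{for all }P\in\mathcal P_{\gamma_{ij}}\text{ and }\alpha\in[m].
$$
This is a cover of $G$. Since $\chi_c(G)\leq k$, it has a coloring, which we view as a map $\varphi\colon V(G)\to[k]$.

The vertices of any one type receive $s$ different values, and by Claim~\ref{claim:partitions} these values meet more than $s/4$ of the $2k/m$ parts. By averaging, there are $\gamma\in\{1,2\}$ and $P\in\mathcal P_\gamma$ such that at least
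$$
\frac{gs/4}{2k/m}=\frac{bm}{8a}=r
$$
types have a vertex with value in $P$. Choose a set $U$ of $r$ such types, and for $i\in U$ choose a vertex $v_i$ of type $i$ with $\varphi(v_i)\in P$. Define $\sigma(i)$ by $\varphi(v_i)=P(\sigma(i))$. If $ij$ is an edge of $Q(\gamma,\sigma)$, then $v_i$ and $v_j$ cannot be adjacent in $G$, because their colors would be matched. This proves the lemma.

\subsection{Proof of Lemma~\ref{lemma:few}}\label{subsec:few}

Let $K\coloneqq m^3$. Given a set $I$ of $K$ types and values $\alpha_i\in[m]$ for $i\in I$, associate with every type $j\notin I$ the word
$$
\sigma_j\in[m]^I,\qquad\sigma_j(i)\coloneqq\pi_{ij}(\alpha_i).
$$
For fixed $I$ and $(\alpha_i)$, these words are uniform and independent. Call a pair of distinct types $j,j'\notin I$ \emph{balanced} if each element of $[m]^2$ equals $(\sigma_j(i),\sigma_{j'}(i))$ for at most $2m$ indices $i\in I$.

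\begin{claim}\label{claim:balanced}
With high probability, for all $I$ and $(\alpha_i)$, some set of at most $2K$ types meets every unbalanced pair.
\end{claim}

\begin{proof}
Since $K/m^2=m$, the Chernoff Bound shows that a given pair is unbalanced with probability at most $2m^2e^{-m/3}$. Disjoint pairs behave independently. So the probability that there are $K$ disjoint unbalanced pairs for some $I$ and $(\alpha_i)$ is at most $(gm\cdot g^2\cdot2m^2e^{-m/3})^K=o(1)$. Otherwise, the types in a maximal collection of disjoint unbalanced pairs form the required set.
\end{proof}

A \emph{configuration} consists of an assignment of types to the elements of $[b]$, a set $I$ of $K$ types not used in this assignment, and, for each $i\in I$, a value $\alpha_i\in[m]$ and a set $S_i\subseteq[b]$. It does not include a graph on $[b]$, and so there are only at most $g^b(gm)^K2^{bK}\leq2^{2bK}$ configurations. For $u,v\in[b]$ with types $j\neq j'$, let
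$$
C_{uv}\coloneqq\{(\sigma_j(i),\sigma_{j'}(i))\,:\,i\in I\text{ and }u,v\in S_i\}.
$$
Call the pair $uv$ \emph{unlucky} if $|C_{uv}|\geq\beta m^2/2$ and $\pi_{jj'}(z)\neq z'$ for all $(z,z')\in C_{uv}$. Let $h\coloneqq\beta b^2/4$.

\begin{claim}\label{claim:unlucky}
With high probability, no configuration has $h$ unlucky pairs whose unordered pairs of types are all different.
\end{claim}

\begin{proof}
Fix a configuration and condition on all the permutations $\pi_{ij}$ with $i\in I$. This determines the sets $C_{uv}$ and leaves the permutations between the types used on $[b]$ uniform and independent.

If $|C_{uv}|\geq\beta m^2/2$, then at least $\beta m/4$ values $z$ are each the first coordinate of at least $\beta m/4$ elements of $C_{uv}$. Reveal $\pi_{jj'}(z)$ for $\beta m/8$ of these values in turn. At each step fewer than $\beta m/8$ images have been used, so $(z,\pi_{jj'}(z))\in C_{uv}$ with conditional probability at least $\beta/8$. Thus $uv$ is unlucky with probability at most $e^{-\beta^2m/64}=e^{-a/64}$.

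These events are independent for different pairs of types. Hence the configuration violates the claim with probability at most
$$
\binom{b^2}he^{-ah/64}\leq(4ea^3e^{-a/64})^h\leq2^{-h}.
$$
As $h=a^{67}/4$ and $bK=a^{56}$, the union bound over all configurations gives $o(1)$.
\end{proof}

Assume the conclusions of both claims, and suppose that a typed graph $F$ with at most $b$ vertices blocks more than $2b$ types. After adding vertices, we may take $V(F)=[b]$. More than $b\geq2K$ of the blocked types do not occur in $F$, so some set $I$ of $K$ of them is blocked using the same $\gamma$. The witnesses $\alpha_i$ and $S_i$, $i\in I$, define a configuration.

Count the incidences between $\gamma$-gaps and the sets $S_i$ containing them. There are at least $\beta b^2K$ in total. Call a $\gamma$-gap \emph{heavy} if it lies in $S_i$ for at least $\beta K$ indices $i$. The other gaps account for at most $\beta b^2K/2$ incidences. A single pair of types accounts for at most $K$ incidences, since the types within each $S_i$ are distinct. So the heavy gaps realize at least $\beta b^2/2$ different pairs of types. By Claim~\ref{claim:balanced}, at most $2Kb\leq\beta b^2/4$ of these pairs are unbalanced.

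If $uv$ is a heavy gap with a balanced pair of types, then $|C_{uv}|\geq\beta K/(2m)=\beta m^2/2$, and condition 3 in the definition of blocking shows that $uv$ is unlucky. We have found $h$ unlucky pairs with different pairs of types, contrary to Claim~\ref{claim:unlucky}. This proves the lemma.

\subsection{Proof of Lemma~\ref{lemma:stars}}\label{subsec:stars}

Complete graphs labeled with no rainbow triangle are known to contain large stars with a single label~\cite{GS}. We find such stars in section graphs by counting triangles, for which we need some control of the degrees.

Let $x\coloneqq am$. For $\gamma\in\{1,2\}$, let $Q_\gamma$ be the graph on $[g]$ formed by all pairs $ij$ with $\gamma_{ij}=\gamma$.

\begin{claim}\label{claim:degrees}
With high probability, the following holds in every section graph with $p=1/(2m)$, and in $Q_1$ and $Q_2$ with $p=1/2$. For every set $X$ of at least $m^3$ vertices, all but at most $2x$ vertices have between $p|X|/2$ and $2p|X|$ neighbors in $X$.
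\end{claim}

\begin{proof}
If this fails, then there is a set $Y$ of $x$ vertices that all have too many, or all have too few, neighbors in $X$. Let $X'\coloneqq X\setminus Y$. Since $x=o(p|X|)$, the number of edges between $Y$ and $X'$ differs from $px|X'|$ by at least $px|X'|/3$. Fix $Y$, $X'$, $\gamma$ and, in the case of a section graph, the values of $\sigma$ on $Y\cup X'$. The number of these edges is then binomial with mean $px|X'|\geq a|X'|/2$, so the deviation has probability at most $2e^{-a|X'|/54}$. For a given size $|X'|\geq x$, there are at most $4(gm)^{2|X'|}$ choices. Since $\ln(gm)=O(\ln a)$, the sum over all choices is $o(1)$.
\end{proof}

Assume the conclusion of the claim. If $p|X|/2\geq m^3$, then applying it to $X$ and to neighborhoods inside $X$ shows that the number of triangles in $X$ is at least
\begin{equation}\label{eq:triangles}
\frac16\,(|X|-2x)\left(\frac{p|X|}2-2x\right)\frac{p^2|X|}4\geq\frac{p^3|X|^3}{60}.
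\end{equation}

Now let $Q=Q(\gamma,\sigma)$ and $F$ be as in the lemma, and put $p\coloneqq1/(2m)$. Note that
$$
pr=\frac b{16a},\qquad p^2r\geq m^3,\qquad x=o(p^3r),\qquad b=o(r).
$$
If $X\subseteq V(Q)$ and $z\geq\max\{|X|,m^3\}$, then all but at most $2x$ vertices of $Q$ have at most $2pz$ neighbors in $X$. (When $|X|<m^3$, first enlarge $X$ to size $m^3$.) This has two consequences.
\begin{enumerate}
\item[(i)] Every $X\subseteq V(Q)$ spans at most $|X|(p|X|+pm^3+x)\leq|X|(p|X|+m^2)$ edges of $Q$.
\item[(ii)] All but at most $6xr^2$ ordered triples of vertices have at most $8p^3r$ common neighbors in $Q$. To see this, choose the three vertices in turn, taking $z=r$, $2pr$, and $4p^2r$.
\end{enumerate}

For each $i\in V(Q)$, divide $N_Q(i)$ into classes according to the label of the edge to $i$. Let $S_i$ be a largest class (empty if $i$ is isolated). Every triangle of $Q$ has a vertex $i$ such that the other two vertices lie in one class of $N_Q(i)$. If $i$ has degree at most $2pr$, then by (i) its classes span at most $2pr(p|S_i|+m^2)$ edges in total. At most $2x$ vertices have larger degree. Comparing with \eqref{eq:triangles}, we obtain
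$$
\frac{p^3r^3}{60}\leq xr^2+\sum_{i\in V(Q)}2pr(p|S_i|+m^2)=2p^2r\sum_{i\in V(Q)}|S_i|+o(p^3r^3).
$$
So the average of $|S_i|$ is at least $pr/130$. Let $U^*$ be the set of those $i$ with $|S_i|\geq pr/260$. By convexity,
$$
\sum_{i\in U^*}|S_i|^3\geq r\left(\frac{pr}{130}\right)^3-r\left(\frac{pr}{260}\right)^3=\Omega(p^3r^4).
$$
On the other hand, a triangle of $F$ can lie in $S_i$ only if $i$ is a common neighbor of its vertices in $Q$. By (ii), the sum over $i$ of the number of triangles in $F[S_i]$ is at most
$$
br^2\cdot8p^3r+6xr^2\cdot r=o(p^3r^4).
$$
Therefore there is $i\in U^*$ such that, with $S\coloneqq S_i$, the graph $F[S]$ has at most $|S|^3/1000$ triangles.

We check that $F[S]$ blocks $i$. Since $|S|\geq4m^3$, the bound \eqref{eq:triangles} for $Q_\gamma$ gives at least $|S|^3/480$ triangles in $Q_\gamma[S]$. At least $|S|^3/1000$ of them are not triangles of $F$, and each of those contains a $\gamma$-gap. A gap lies in at most $|S|$ of these triangles, so the number of $\gamma$-gaps in $S$ is at least
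$$
\frac{|S|^2}{1000}=\Omega\left(\frac{b^2}{a^2}\right),
$$
which exceeds $\beta b^2$. Finally, let $\alpha\coloneqq\sigma(i)$. As $S\subseteq N_Q(i)$, we have $\sigma(j)=\pi_{ij}(\alpha)$ for all $j\in S$. A $\gamma$-gap $jj'$ in $S$ is not an edge of $F$, hence not an edge of $Q$, although $\gamma_{jj'}=\gamma$. So $\pi_{jj'}(\sigma(j))\neq\sigma(j')$, which is condition 3 in the definition of blocking. This proves the lemma.

\subsection{Finishing the proof of Theorem~\ref{theo:main}}\label{subsec:last}

Fix a pattern satisfying the conclusions of Lemmas~\ref{lemma:few} and~\ref{lemma:stars}. Let $\Gamma_1$ and $\Gamma_2$ be the graphs given by Theorem~\ref{theo:labels} for
$$
\ell_1\coloneqq ab=a^{36}\qquad\text{and}\qquad\ell_2\coloneqq\ell_1^{24}=a^{864}.
$$
Denote their vertex sets by $V_1$, $V_2$ and their orders by $n_1$, $n_2$. Put $\nu_1\coloneqq g^{4b}$ and $\nu_2\coloneqq(gn_1)^b$. Since $\ln g=O(\ln a)$ and $\log_2n_1=3\ell_1^{23}$, we have
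\begin{equation}\label{eq:room}
bg\nu_1\leq2^{\ell_1}\qquad\text{and}\qquad bg\nu_2\leq\nu_2^2\leq2^{\ell_2}.
\end{equation}

\paragraph{The graph}

By \eqref{eq:room}, we can identify the nonempty sets of at most $2b$ types with distinct labels of $\Gamma_1$. Let $F_0$ be the typed graph on $[g]\times V_1$ in which $(i,\omega)$ has type $i$, and $(i,\omega)$ is adjacent to $(j,\omega')$ if and only if $i\neq j$ and $\omega\omega'$ is an edge of $\Gamma_1$ whose label is a set containing $i$ and $j$.

Let $B$ and $B'$ be nonempty subsets of $V(F_0)$ of size at most $b$. Call the unordered pair $\{B,B'\}$ \emph{compatible} if $B$ and $B'$ have no type in common, $F_0[B]$ blocks no type occurring in $B'$, and $F_0[B']$ blocks no type occurring in $B$. There are at most $\nu_2^2$ compatible pairs, so we can identify them with distinct labels of $\Gamma_2$.

Let $w$ be a positive integer and put $s\coloneqq n_1n_2w$. The graph $G$ has vertex set
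$$
V(G)\coloneqq[g]\times V_1\times V_2\times[w].
$$
The type of a vertex is its first coordinate, and its \emph{shadow} is the vertex of $F_0$ formed by its first two coordinates. Two distinct vertices of $G$ are \emph{nonadjacent} if and only if
\begin{enumerate}
\item their shadows are adjacent in $F_0$; and
\item their $V_2$-coordinates form an edge of $\Gamma_2$ whose label is a compatible pair $\{B,B'\}$ with one of the two shadows in $B$ and the other in $B'$.
\end{enumerate}
In particular, the vertices of each type form a clique of size $s$, and $4$ divides $s$.

\begin{claim}\label{claim:chi}
$\chi_c(G)>ab^2s$.
\end{claim}

\begin{proof}
Suppose not, and take $Q$ and the vertices $v_i$ from Lemma~\ref{lemma:reduction}. Let $F$ be the graph on $V(Q)$ in which $ij$ is an edge if and only if the shadows of $v_i$ and $v_j$ are adjacent in $F_0$. Then $F\supseteq Q$.

A triangle of $F$ gives a triangle of $\Gamma_1$, two of whose edges have the same label. This label is a set of at most $2b$ types containing all three vertices of the triangle in $F$. Thus every triangle of $F$ can be specified by an edge of $F$ and a member of its label, and $F$ has at most $\binom r2\cdot2b\leq br^2$ triangles.

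Give each edge $ij$ of $Q$ the label of the edge of $\Gamma_2$ between the $V_2$-coordinates of $v_i$ and $v_j$. This labeling has no rainbow triangle. By Lemma~\ref{lemma:stars}, there are $i$ and $S\subseteq N_Q(i)$ such that $F[S]$ blocks $i$ and all edges from $i$ to $S$ have the same label $\{B,B'\}$. Say the shadow of $v_i$ is in $B$. Since $B$ and $B'$ are disjoint, the shadow of $v_j$ is in $B'$ for every $j\in S$. Hence $F_0[B']$ contains $F[S]$ as an induced typed subgraph, and so it blocks the type $i$, which occurs in $B$. This contradicts the compatibility of $\{B,B'\}$.
\end{proof}

\begin{claim}\label{claim:minor}
$G$ does not contain $4b^2s$ disjoint, pairwise touching sets of vertices.
\end{claim}

\begin{proof}
Consider $4b^2s$ disjoint nonempty subsets of $V(G)$. We will find two that do not touch. Since $|V(G)|=b^3s$, at most $b^2s$ of the sets have more than $b$ vertices, and we discard these.

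The \emph{shadow} of a remaining set is the set $B$ of the shadows of its vertices. Its \emph{profile} is the pair $(T,Z)$, where $T$ is the set of types occurring in $B$ and $Z$ consists of $T$ and the types blocked by $F_0[B]$. By Lemma~\ref{lemma:few}, $|Z|\leq3b$. There are at most $\nu_2$ possible shadows and at most $\nu_1$ possible profiles. First discard the sets whose shadow occurs fewer than $s/\nu_2$ times. Then discard those whose profile occurs fewer than $s/\nu_1$ times among the sets still present. The shadow determines the profile, so the second step removes either all or none of the sets with a given shadow. We have lost at most $2s$ further sets, and at least $2b^2s$ remain.

Each type occurs in at most $s$ of the sets. So for a given profile $(T,Z)$, at most $3bs$ sets contain a type from $Z$. It follows that two remaining sets, chosen uniformly and independently, have profiles $(T,Z)$ and $(T',Z')$ satisfying
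\begin{equation}\label{eq:profiles}
T\cap Z'=T'\cap Z=\emptyset
\end{equation}
with probability at least $1-3/b>0$. Fix two such profiles.

For $j\in\{1,2\}$, each element of $V_j$ is the $V_j$-coordinate of exactly $gs/n_j$ vertices of $G$. So the projection of one of our sets to $V_j$ meets the projections of at most $bgs/n_j$ of the sets, itself included. Choosing greedily and using \eqref{eq:room}, we see that
\begin{enumerate}
\item[($\ast$)] any collection of at least $s/\nu_j$ remaining sets includes at least $n_j/(bg\nu_j)\geq2^{-\ell_j}n_j$ sets with pairwise disjoint projections to $V_j$.
\end{enumerate}

Apply ($\ast$) with $j=1$ to the sets with profile $(T,Z)$ and to the sets with profile $(T',Z')$. Property 2 of $\Gamma_1$, for the label $T\cup T'$, gives one set of each profile such that their shadows $B$ and $B'$ are completely joined in $F_0$. By \eqref{eq:profiles}, the pair $\{B,B'\}$ is compatible.

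Now apply ($\ast$) with $j=2$ to the sets with shadow $B$ and to the sets with shadow $B'$. Property 2 of $\Gamma_2$ gives one set of each kind such that their projections to $V_2$ are completely joined by edges labeled $\{B,B'\}$. Every pair of vertices between these two sets meets both conditions for being nonadjacent in $G$, so the sets do not touch.
\end{proof}

\paragraph{Choosing the parameters}

We have $\log_2n_2=3\ell_2^{23}=3a^{19872}$, and hence $4b^2n_1n_2\leq\exp(a^{19900})$. Given a large $t$, let $a$ be the greatest even integer not exceeding $(\ln t)^{1/19900}$. Then $4b^2n_1n_2\leq t$, so we can choose $w\geq1$ with
$$
t/2<4b^2s\leq t.
$$
By Claim~\ref{claim:minor}, $G$ does not contain $t$ disjoint, pairwise touching sets. It has $b^3s\leq a^{35}t\leq t(\ln t)^{1/500}$ vertices. Finally, Claim~\ref{claim:chi} gives
$$
\chi_c(G)>ab^2s>\frac{at}8\geq t(\ln t)^{1/20000}
$$
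for all sufficiently large $t$. This proves Theorem~\ref{theo:main}$'$, and with it Theorem~\ref{theo:main}.

\end{document}
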